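\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\h}{\mathfrak h}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ext}{\bigwedge\nolimits}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SP}{Sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}

\title{Hairy graphs and the top-dimensional homology\\ of $\Out(F_r)$ and $\Aut(F_r)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The abelianization of the stable Lie algebra of symplectic derivations of a free Lie algebra is graded by rank. Conant, Kassabov and Vogtmann described its rank $r$ part by twisted cohomology of $\Out(F_r)$ in degree $2r-3$, and computed it for $r\le 2$. We prove that it is nonzero in every rank, and that each irreducible symplectic representation occurs in rank $r$ with multiplicity $r^{(1+o(1))r}$. In particular the rational cohomology of $\Out(F_r)$ and $\Aut(F_r)$ in the virtual cohomological dimension grows superexponentially, contrary to a conjecture of Church, Farb and Putman. Together with known computations in low rank, our cycles show that this cohomology is nonzero exactly when $r\geq 7$ and $r\geq 6$ respectively. They also show that the homology cobordism group of a surface of genus at least two, with one boundary component, has infinite-dimensional rational abelianization.
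\end{abstract}
\maketitle

\section{Introduction}

Trivalent trees with leaves labeled by vectors in a symplectic space $V$ can be glued to one another, and the resulting Lie algebra $\h_V$ links several parts of low-dimensional topology. It receives the Johnson homomorphisms of mapping class groups and homology cylinders \cite{Morita,GL}. By a theorem of Kontsevich, the homology of its stabilization $\h_\infty$ computes the cohomology of the groups $\Out(F_r)$ \cite{Ko,CV}. In each of these settings one wants to know its abelianization.

Morita \cite{Morita} found a first series of abelian quotients. Conant, Kassabov and Vogtmann \cite{CKV} embedded the whole abelianization $\h_\infty^{\ab}$ in the first homology $\bigoplus_r H_{1,r}$ of a complex of hairy graphs, graded by the rank $r$ of the graphs. They proved that
$$H_{1,r}\cong H^{2r-3}(\Out(F_r);\Q[V^{\oplus r}])\qquad (r\geq 2),$$
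and computed $H_{1,2}$ in terms of modular forms. Conant \cite{Conant} later found infinite families in rank $3$. As far as we know, the only information in rank $4$ and higher has come from computer calculations in finitely many degrees.

Our first main theorem determines the logarithmic growth rate of every isotypic component. For a partition $\lambda$, let $m_\lambda(r)$ be the multiplicity of the Schur functor $\mathbb S_\lambda V$ in $H_{1,r}$. This is the dimension of $H^{2r-3}(\Out(F_r);\mathbb S_\lambda H^1(F_r;\Q))$. By \cite{CKV2} it is also the multiplicity of the symplectic representation $\mathbb S_{\langle\lambda\rangle}V$ in the degree $2r-2+|\lambda|$ part of $\h_\infty^{\ab}$.

\begin{mainthm}\label{thm:growth}
There is a constant $c>0$ such that, for every partition $\lambda$ and all $r$ sufficiently large in terms of $\lambda$,
$$\Big(\frac{c\,r}{\log^2 r}\Big)^r\ \le\ m_\lambda(r)\ \le\ r^r .$$
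In particular $\log m_\lambda(r)\sim r\log r$.
\end{mainthm}

The ranks which can occur in degree $d$ are at most $d/2+1$. From degree $15$ on, every rank between $3$ and this bound does occur. The case of rank $3$ and even degree is due to Conant \cite{Conant}.

\begin{mainthm}\label{thm:support}
If $d\geq 15$ and $3\le r\le d/2+1$, then the rank $r$ part of $\h_\infty^{\ab}$ is nonzero in degree $d$.
\end{mainthm}

Our main applications concern the partitions $\emptyset$ and $(1)$. These give the rational cohomology of $\Out(F_r)$ and $\Aut(F_r)$ in their virtual cohomological dimensions $2r-3$ and $2r-2$. Morita conjectured that the first of these groups always vanishes, and Bartholdi \cite{Bartholdi} found by computer that it does not for $r=7$. The calculations have since been extended to $\Out(F_9)$ and $\Aut(F_7)$ \cite{BW,GVW}, where the dimensions are $24$ and $2$. We settle all remaining ranks.

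\begin{mainthm}\label{thm:range}
Let $r\geq 2$. Then $H^{2r-3}(\Out(F_r);\Q)\neq 0$ if and only if $r\geq 7$, and $H^{2r-2}(\Aut(F_r);\Q)\neq0$ if and only if $r\geq 6$.
\end{mainthm}

We prove nonvanishing by hand for $\Out(F_r)$ with $r\geq 9$, and for $\Aut(F_r)$ with $r=6$ or $r\geq 8$. For the finitely many other cases we quote \cite{Ohashi,Bartholdi,BW,GVW}.

Church, Farb and Putman \cite[Conjecture 12]{CFP} conjectured that, in each fixed codimension, the rational cohomology of these groups eventually depends only on the parity of $r$. Theorem~\ref{thm:growth} disproves this in codimension zero. Borinsky and Vogtmann \cite{BV} showed that the Euler characteristic of $H^*(\Out(F_r);\Q)$ is asymptotic to $-e^{-1/4}(r/e)^r/(r\log r)^2$. This forces a great deal of cohomology in odd degrees, but does not say in which ones. Theorem~\ref{thm:growth} exhibits explicit classes in a single odd degree, in a number with the same logarithmic growth. For comparison, Kupers, Miller and Patzt have recently proved that all the Morita classes, which have even degree, are nonzero, while the first two Eisenstein cycles of \cite{CKV} have turned out to be boundaries; see \cite{GVW} for both results.

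The construction also works without stabilization. Morita, Sakasai and Suzuki \cite{MSS} found an invariant abelian quotient of $\h_V$ in degree $12$ for $\dim V\geq 4$. Massuyeau and Sakasai \cite{MS} used it to show that the group $\mathcal C_g$ of homology cobordisms of a genus $g$ surface with one boundary component has nontrivial rational abelianization.

\begin{mainthm}\label{thm:genus}
Let $\dim V=2g\geq 4$. In every degree $d\geq 40$ divisible by $4$ there is a nonzero $\SP(V)$-invariant linear function on $\h_V$ which vanishes on brackets. Consequently $H_1(\mathcal C_g;\Q)$ is infinite-dimensional.
\end{mainthm}

All of our classes are built in the same way. We start from the Eisenstein class in rank $2$, realized on a punctured torus. We attach one set of new edges along the boundary circle of the torus, and then a second set along arbitrary cycles. The result is a linear function on $H_{1,r}$, given by a sum over all ways of decomposing a graph into these three layers. To see that it is nonzero we evaluate it on a graph for which essentially only one decomposition contributes.

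Several ingredients come from earlier work. Lemma~\ref{lem:hairs} is a dual form of the proof of \cite[Theorem 8.8]{CKV}, and the cutting map is dual to the self-gluing maps of \cite{CHKV}. The expansion of a trivalent graph as a signed sum of surfaces is standard in the theory of Vassiliev invariants \cite{BN}. Sliding edges around a commutator is suggested by the abelian subgroups used by Bestvina, Bux and Margalit \cite{BBM}. Gaboriau and No\^us \cite{GN} used poly-free subgroups of full dimension to show that the top $\ell^2$-Betti numbers of $\Out(F_r)$ and $\Aut(F_r)$ are nonzero, which gives top-dimensional homology for subgroups of large finite index. They also announce work with Bartholdi on explicit classes coming from those subgroups.

We do not obtain an asymptotic formula. The two bounds in Theorem~\ref{thm:growth} differ by a factor $e^{O(r\log\log r)}$, and it remains open whether the top Betti number of $\Out(F_r)$ is asymptotic to the absolute value of the Euler characteristic.

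\section{Review of hairy Lie graphs and the abelianization of $\h$}

All vector spaces and homology groups are over $\Q$.

\subsection{Lie graphs}

\begin{definition}
A \emph{Lie graph} is a finite connected graph with $s$ univalent vertices labeled $1,\dots,s$, all other vertices being trivalent. The edges at univalent vertices are called \emph{hairs}. There is a cyclic order at each trivalent vertex, and some edges other than hairs are oriented. Deleting the oriented edges must leave a forest, whose components are called \emph{spiders}.
\end{definition}

From now on \emph{vertex} means trivalent vertex, and a Lie graph has a single spider unless we say otherwise. A \emph{leg} is a hair or an end of an oriented edge. A Lie graph $G$ of rank $r$ has $r$ oriented edges and $2r-2+s$ vertices, and the latter number is its \emph{degree}. Each oriented edge $e$ closes up through the spider to a unique embedded cycle, which we also call $e$. These cycles form a basis of $H_1(G)$, and we write $e^*$ for the elements of the dual basis of $H^1(G)$.

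\begin{definition}
The space $A_{r,s}$ is spanned by Lie graphs of rank $r$ with $s$ hairs, subject to the following relations.
\begin{itemize}
\item[(AS)] Reversing a cyclic order or an oriented edge changes the sign.
\item[(IHX)] The Jacobi identity holds along each unoriented edge joining two vertices.
\item[(B)] Let $G$ have two spiders, and suppose that all edges between them point from the first to the second. Then $\sum_e G_e=0$, where $e$ runs over these edges and $G_e$ is obtained by making $e$ unoriented.
\end{itemize}
\end{definition}

\subsection{Relation with $\h$ and with automorphism groups}

Relation (B) is the boundary operator of the hairy graph complex of \cite{CKV}, so
$$H_{1,r}=\bigoplus_s A_{r,s}\otimes_{\Sigma_s}V^{\otimes s}.$$
Thus $m_\lambda(r)$ is the multiplicity in $A_{r,|\lambda|}$ of the irreducible representation of the symmetric group indexed by $\lambda$. As recalled in the introduction, it is also the multiplicity of $\mathbb S_{\langle\lambda\rangle}V$ in the corresponding part of $\h_\infty^{\ab}$ \cite{CKV2}. For $r\geq2$, \cite[Theorem 11.1]{CKV} gives
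\begin{equation}\label{eq:groups}
A_{r,0}\cong H^{2r-3}(\Out(F_r);\Q),\qquad A_{r,1}\cong H^{2r-2}(\Aut(F_r);\Q).
\end{equation}

The Lie algebra $\h_V$ is spanned by spiders with legs labeled by vectors in $(V,\omega)$. Let $t$ be such a spider, of degree $2r-2$. Sum over all ways of joining its legs in pairs by oriented edges, multiplying by $\omega(u,v)$ for each edge from a label $u$ to a label $v$. The result $\Tr_0(t)\in A_{r,0}$ is the hairless part of the trace map of \cite{CKV}. It is $\SP(V)$-invariant, and it vanishes on brackets because the trace is a chain map \cite[Proposition 4.2]{CKV}.

\section{Weight systems and the cutting map}

\begin{definition}
Let $M$ be a functor on vector spaces and let $k\geq 2$. A \emph{weight system} of rank $k$ with values in $M$ assigns to each hairless Lie graph $G$ of rank $k$ an element $z(G)\in M(H_1(G))$. The assignment must be compatible with isomorphisms and satisfy \textup{(AS)}, \textup{(IHX)} and \textup{(B)}.
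\end{definition}

In (IHX) the three homology groups are identified by collapsing the central edge. In the other relations the underlying graph does not change.

\subsection{Hairs}

Let $G$ be a Lie graph of rank $k$ with $t$ hairs, in which no vertex carries two hairs. Erase the hairs and smooth the resulting bivalent vertices. Since the spider is connected, each edge of the new graph contains at most one oriented edge of $G$. So we obtain a hairless Lie graph $\overline G$.

A hair $h$ is attached to an edge of $\overline G$. Direct this edge so that the cyclic order at the base of $h$ is (incoming, outgoing, $h$). Let $p_h\in H^1(\overline G)$ be the class which counts algebraically how often a cycle crosses the directed edge.

\begin{lemma}\label{lem:hairs}
Let $z$ be a weight system of rank $k$ with values in $H^{\otimes t}$. Put $z^\sharp(G)=0$ if some vertex of $G$ carries two hairs, and otherwise put
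$$z^\sharp(G)=\langle z(\overline G),\,p_1\otimes\dots\otimes p_t\rangle .$$
Then $z^\sharp$ is a linear function on $A_{k,t}$.
\end{lemma}

\begin{proof}
Reversing the cyclic order at the base of $h$ negates $p_h$. The other cases of (AS) follow from (AS) for $z$.

For (IHX) we may assume that no vertex away from the central edge carries two hairs. Let $j$ be the number of hairs among the four half-edges adjacent to the central edge. If $j=0$, the relation is (IHX) for $z$. If $j=1$, it is the sum of the three ways of placing the hair on an edge next to a vertex of $\overline G$, on the same side as seen from that vertex. The graph $\overline G$ is the same in all three terms, and the three classes $p_h$ add up to zero. If $j=2$, the relation equates a graph having two hairs at one vertex with the difference of the two orders of these hairs along an edge. Both sides have value zero. If $j\geq 3$, every term has a vertex with two hairs.

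For (B) we may again assume that no vertex carries two hairs. If both spiders contain a vertex of $\overline G$, the relation is (B) for $z$. Otherwise one spider lies inside an edge of $\overline G$, between two oriented edges which point in opposite directions. The two terms then differ only in the orientation of this edge of $\overline G$, so they cancel.
\end{proof}

\subsection{Cutting edges}

Let $y$ be an oriented edge of a Lie graph $G$ with $s$ hairs. Cut $y$ into two hairs, labeled $s+1$ at its initial end and $s+2$ at its terminal end, and subtract the same graph with these two labels exchanged. Let $\kappa(G)$ be the sum of the results over all $y$.

\begin{lemma}
This defines a linear map $\kappa\colon A_{r,s}\to A_{r-1,s+2}$.
\end{lemma}

\begin{proof}
Relations (AS) and (IHX) are clearly preserved. Apply $\kappa$ to a relation $\sum_e G_e$ of type (B), and collect the terms in which a given edge $y$ is cut. There are none if $y$ is the only edge between the spiders. Otherwise they form the difference of two relations of type (B), for the two labelings of $G$ cut at $y$.
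\end{proof}

For the rest of the paper we take
$$M(H)=S^m\big(\ext^2H\big)\otimes H^{\otimes s}\subset H^{\otimes(2m+s)} .$$
We write $(uv)$ for $u\wedge v$, regarded as an element of the symmetric algebra. A basis of $H$ gives a basis of $M(H)$ consisting of monomials. Pairing with the corresponding monomial in the dual basis extracts a coefficient, up to a nonzero factor.

A weight system $z$ of rank $k$ with values in $M$ gives a linear function $z^\sharp\circ\kappa^m$ on $A_{k+m,s}$, where the new hairs correspond to the factor $S^m(\ext^2H)$. After rescaling, this function is
\begin{equation}\label{eq:Phi}
\Phi(G)=\sum_{Y}\Big\langle z(\overline{G_Y}),\ \prod_{y\in Y}(p_{y^-}\,p_{y^+})\otimes p_1\otimes\dots\otimes p_s\Big\rangle .
\end{equation}
Here $G_Y$ is obtained by cutting each edge $y\in Y$ into hairs $y^-$ and $y^+$. The sum is over the sets $Y$ of $m$ oriented edges for which no vertex of $G_Y$ carries two hairs.

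\section{Weight systems from the punctured torus}

\subsection{Period elements}
Given $\phi\in M(\Q^{n+2})$ and vectors $a,b,x_1,\dots,x_n\in H$, we write $\phi(a,b;x)\in M(H)$ for the result of substituting these vectors for the standard basis.

\begin{definition}
We call $\phi$ a \emph{period element} if it is odd in each of its $n+2$ arguments, symmetric in $a$ and $b$, symmetric in the $x_i$, and satisfies
\begin{equation}\label{eq:period}
\phi(a,b;x)+\phi(b-a,-a;x)+\phi(-b,a-b;x)=0 .
\end{equation}
\end{definition}

For $n=0$ these are the relations found in rank $2$ in \cite[Proposition 8.6]{CKV}. We will need only solutions of Eisenstein type.

\begin{lemma}\label{lem:eis}
Let $N\geq 1$ be odd. Suppose that $f(b;x)$ is even in $b$, odd in each $x_i$ and symmetric in the $x_i$. Then
$$\phi(a,b;x)=(ab)^N\big(f(b;x)-f(a;x)\big)$$
is a period element.
\end{lemma}

\begin{proof}
The parity and symmetry conditions are immediate. The three pairs of vectors in \eqref{eq:period} have the same wedge product, and the six values of $f$ cancel in pairs.
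\end{proof}

\subsection{The construction}

Let $G$ be a hairless Lie graph of rank $n+2$. A \emph{thickening} $\sigma$ of $G$ is any choice of cyclic orders at its vertices. Its sign is $(-1)^j$, where $j$ is the number of vertices at which it differs from the given orders. It turns each subgraph of $G$ into an oriented surface with boundary.

Choose two oriented edges $a,b$, and let $X=\{x_1,\dots,x_n\}$ be the set of the others. The thickened graph $G-X$ is a surface $R$, which is either a pair of pants or a punctured torus. Suppose it is a punctured torus. Both ends of $x_i$ are attached to the circle $\partial R$. Let $\hat x_i\in H_1(G)$ be the class of $x_i$ closed up by an arc of $\partial R$. The choice of arc is irrelevant, since $\partial R$ is null-homologous. Define
$$z_{a,b}(G)=\sum_{\sigma}\sgn(\sigma)\,\phi(a,b;\hat x_1,\dots,\hat x_n),\qquad z_\phi(G)=\sum_{\{a,b\}}z_{a,b}(G),$$
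where the first sum is over the thickenings for which $R$ is a punctured torus.

\begin{lemma}\label{lem:hanging}
If $G-X$ contains a subtree which is joined to the rest of $G-X$ by a single edge, then $z_{a,b}(G)=0$.
\end{lemma}

\begin{proof}
The thickened subtree is a disc, glued to the rest of $R$ along one boundary arc. Up to homotopy in $R$ fixing the endpoints, an arc of $\partial R$ is determined by its endpoints and by its part outside this disc. So changing the cyclic order at one vertex of the subtree changes neither the topological type of $R$ nor the classes $\hat x_i$. It does change $\sgn(\sigma)$.
\end{proof}

\begin{proposition}
If $\phi$ is a period element, then $z_\phi$ is a weight system of rank $n+2$.
\end{proposition}

\begin{proof}
Reversing a cyclic order changes the sign of every thickening. Reversing an oriented edge negates one argument of $\phi$. This gives (AS).

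The value $\phi(a,b;\hat x)$ depends only on the ribbon graph obtained by collapsing any given unoriented edge. In an IHX relation, the twelve signed thickenings near the central edge give six cyclic orders at the collapsed vertex, each twice and with opposite signs. This is the Jacobi identity for commutators, and it gives (IHX).

Now let $G$ have two spiders, and hence $n+3$ oriented edges. In $\sum_e z_\phi(G_e)$, collect the terms with a given set $X$. Three oriented edges lie outside $X$, and $e$ runs over those among them which join the two spiders. The surface $R$ and the classes $\hat x_i$ depend on $\sigma$ but not on $e$.

Suppose that all three edges $e_1,e_2,e_3$ join the spiders. Put $a=e_1-e_3$ and $b=e_2-e_3$ in the graph with both spiders collapsed. Making $e_3$, $e_1$ or $e_2$ unoriented gives the pair of cycles $(a,b)$, $(b-a,-a)$ or $(-b,a-b)$. These terms cancel by \eqref{eq:period}.

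If exactly two edges join the spiders, the two pairs of cycles have the form $(a,b)$ and $(-a,b)$. These terms cancel because $\phi$ is odd.

Finally suppose that only one edge joins the spiders. If the other two lie on different spiders, then $R$ is always a pair of pants. If they lie on the same spider, the other spider is a subtree as in Lemma~\ref{lem:hanging}. In both cases the contribution is zero.
\end{proof}

\subsection{Leading terms}

Grade $M(H_1(G))$ by total degree in the basis vectors $x_1,\dots,x_n$, giving $a$ and $b$ degree zero. \emph{From now on $\phi$ is homogeneous of degree $D+2n$ in this sense.}

\begin{lemma}\label{lem:leading}
We have $z_{a,b}(G)=0$ unless the cycles $a$ and $b$ form a theta graph $\Theta$ containing every vertex of $G$. In that case $z_{a,b}(G)$ has degree at most $D$, and its degree $D$ part is
$$\pm2\,\partial\phi(a,b;x).$$
Here $\partial$ is a product of $2n$ derivations, one for each end of each $x_i$. The derivation sends $x_i$ to the cycle of $\Theta$ which avoids the edge of $\Theta$ carrying that end, and kills the other basis vectors. The degree $D$ part does not depend on the positions of the ends along their edges of $\Theta$.
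\end{lemma}

\begin{proof}
The cycles $a$ and $b$ are either disjoint or form a theta graph. If they are disjoint, $R$ is always planar. If a vertex lies off $\Theta$, Lemma~\ref{lem:hanging} applies.

So suppose that $\Theta$ contains every vertex. Two of the four thickenings of $\Theta$ are tori, and they differ at both vertices of $\Theta$. Reversing all the cyclic orders of $G$ preserves the classes $\hat x_i$. It also preserves the sign, since $G$ has an even number of vertices. The two tori therefore contribute equally, and we fix one of them.

Changing the cyclic order at an end of $x_i$ moves that end to the other side of its edge of $\Theta$. If the edges of $\Theta$ are suitably named $e_1,e_2,e_3$, the boundary circle reads $e_1e_2^{-1}e_3e_1^{-1}e_2e_3^{-1}$. Thus the boundary arc between the two sides of $e_1$ represents $\pm(e_2-e_3)$, and similarly for the other edges. Hence $\hat x_i$ changes by $\pm c$, where $c$ is the cycle in the statement. The sign depends only on the edge, on the original side, and on whether the end is initial or terminal.

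The signed sum over the two sides is therefore a finite difference of $\phi$ in the variable $x_i$, with step $\pm c$. By Taylor's formula this is plus or minus the derivation $x_i\mapsto c$, up to terms of lower degree. Finally $\hat x_i\equiv x_i$ modulo the span of $a$ and $b$, so replacing $\hat x_i$ by $x_i$ also affects only terms of lower degree.
\end{proof}

\section{Test graphs}

Let $\Phi$ be the linear function \eqref{eq:Phi} associated to $z_\phi$. It is defined on $A_{r,s}$, where $r=n+2+m$. Expanding $z_\phi$ gives
$$\Phi(G)=\sum\Phi_{a,b,X}(G),$$
where the sum is over partitions of the oriented edges into a pair $\{a,b\}$, a set $X$ of size $n$ and a set $Y$ of size $m$.

\subsection{The value of one term}

Call such a partition \emph{admissible} if the following hold.
\begin{itemize}
\item The cycles $a$ and $b$ form a theta graph $\Theta$.
\item There are $n$ disjoint arcs, called \emph{chords}, which meet $\Theta$ exactly in their endpoints. Each consists of one edge of $X$ and some unoriented edges.
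\item Every vertex lies on $\Theta$ or on a chord.
\end{itemize}
The endpoints of a chord are its \emph{feet}. The three edges of $\Theta$ are the \emph{$a$-edge}, the \emph{$b$-edge} and the \emph{middle edge}, which is common to the two cycles.

Suppose that the middle edge has no interior vertices. In the operator $\partial$ of Lemma~\ref{lem:leading}, a foot of the chord $x_i$ on the $b$-edge gives the derivation $x_i\mapsto a$, and a foot on the $a$-edge gives $x_i\mapsto b$. Assign to each hair, and to each end of an edge in $Y$, the letter $a$, $b$ or $x_i$ of the edge or chord on which it lies. Each edge in $Y$ then gives a factor $(uv)$, and each hair gives a tensor factor. Their product is a monomial $\mu\in M(H)$, or zero.

\begin{proposition}\label{prop:term}
\ \begin{enumerate}
\item If $\Phi_{a,b,X}(G)\neq0$, then the partition is admissible and at most $D$ vertices lie off $\Theta$.
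\item If moreover exactly $D$ vertices lie off $\Theta$, then every chord has an odd number of interior vertices.
\item Suppose that the partition is admissible, that exactly $D$ vertices lie off $\Theta$, and that the middle edge has no interior vertices. Then $\Phi_{a,b,X}(G)\ne0$ if and only if $\mu$ occurs in $\partial\phi$. The value is unchanged if interior vertices of the $b$-edge are slid along it, past each other or past $b$, keeping their cyclic orders.
\end{enumerate}
\end{proposition}

\begin{proof}
For the term to be nonzero, no vertex of $G_Y$ may carry two hairs, and every vertex of $\overline{G_Y}$ must lie on $\Theta$ by Lemma~\ref{lem:leading}. This is admissibility. Each interior vertex of the chord $x_i$ carries a hair $h$ of $G_Y$ with $p_h=\pm x_i^*$. As $z_{a,b}$ has degree at most $D$, there are at most $D$ such vertices.

If there are exactly $D$, only the leading term $\pm2\,\partial\phi$ contributes to the pairing, and the classes of the hairs on $\Theta$ matter only modulo the $x_i^*$. Since $\partial\phi$ is odd in each $x_i$, we get (2). Modulo the $x_i^*$, a hair on the $a$-edge has class $\pm a^*$ and a hair on the $b$-edge has class $\pm b^*$. The sign depends only on the side on which the hair is attached. Together with the last sentence of Lemma~\ref{lem:leading}, this gives (3).
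\end{proof}

\subsection{Graphs with a single contributing theta graph}

Consider a spider of the following shape. It has a middle edge, with two paths $A_1,A_2$ leaving one end and two paths $B_1,B_2$ leaving the other. We call these four paths \emph{arms}. Further paths, called \emph{branches}, may leave vertices of the arms. All remaining half-edges are legs. The \emph{length} of an arm or branch is its number of vertices, not counting the vertex from which it leaves. Its last vertex is its \emph{tip}, and carries two legs.

\begin{definition}
Such a spider is \emph{$\ell$-long}, where $\ell\geq1$, if each arm ends with $\ell$ vertices from which no branch leaves, every branch has length at most $\ell$, and at most one branch has length $\ell$.
\end{definition}

\begin{lemma}\label{lem:long}
Suppose that the spider of $G$ is $\ell$-long and that its branches have total length $D$. Let two oriented edges have cycles which together miss at most $D$ vertices. Then they miss exactly $D$ vertices, and their four ends lie at four different tips. At least three of these are tips of arms, and all four are if no branch has length $\ell$.
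\end{lemma}

\begin{proof}
Let there be $q$ branches. Together with the last $\ell$ vertices of each arm, they give $q+4$ disjoint paths, each joined to the rest of the spider by a single edge. The cycle of an oriented edge meets such a path only if the edge has an end on it. So at least $q$ of the paths are missed entirely. Any $q$ of them have total length at least $D$. Hence exactly $q$ are missed, and the other four have length $\ell$ and are completely covered. Each of these four contains exactly one end, which must be at its tip.
\end{proof}

\begin{definition}
A \emph{test graph} is a Lie graph with an $\ell$-long spider and with oriented edges $a,b,w_1,w_2,w_3$ as follows. The edge $a$ joins the tips of $A_1$ and $A_2$, and $b$ joins the tips of $B_1$ and $B_2$. Each $w_i$ joins a vertex of $A_1\cup A_2$ to a vertex of $B_1\cup B_2$. The remaining legs at the tips of $A_1,A_2,B_1,B_2$ belong to $w_1,w_2,w_2,w_3$ respectively.
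\end{definition}

\begin{corollary}\label{cor:test}
If the branches of a test graph $G$ have total length $D$, then only the pair $\{a,b\}$ contributes to $\Phi(G)$. In a nonzero term, each branch carries exactly one end of an edge of $X$, and this end is at its tip.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:term}(1), Lemma~\ref{lem:long} applies to any contributing pair. Each edge of the pair has an end at the tip of an arm, so it is one of $a,b,w_1,w_2,w_3$. The edges $w_1$ and $w_3$ each have an end which is not at a tip, and $w_2$ shares a tip with both $a$ and $b$. This leaves only $\{a,b\}$. The second statement follows from admissibility.
\end{proof}

We will build graphs from a monomial $\mu$ and a list of feet. Start with $\Theta$, and attach $n$ chords with their feet on the prescribed edges. For each factor $(uv)$ of $\mu$, add an oriented edge from a new vertex on $u$ to a new vertex on $v$. For each tensor factor, add a hair on the corresponding edge or chord. We are free to choose the order of the vertices along each edge or chord, and where among them to put the oriented edges $a,b,x_i$. The two halves of the $a$-edge become $A_1,A_2$, and those of the $b$-edge become $B_1,B_2$. Each half of a chord which contains a vertex becomes a branch. If $(ab)^3$ divides $\mu$, we always arrange the tips of the arms as in a test graph, unless we say otherwise.

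\section{Cycles in the top homology of $\Out(F_r)$ and $\Aut(F_r)$}

We use four families of period elements, given by Lemma~\ref{lem:eis} with $N\geq1$ odd. In the table, the column ``feet'' lists for each chord the edges of $\Theta$ on which its feet lie. We have $s=0$ and $n=2$ in the first two rows, and $s=1$ and $n=1$ in the last two.
$$
\begin{array}{c|l|l|l|c|c}
&f(b;x)&\text{feet}&\mu&D&r\\ \hline
\mathrm{I}&(x_1x_2)^2(bx_1)(bx_2)&bb,\ ab&(ab)^{N+3}(x_1x_2)&2&N+8\\
\mathrm{II}&(x_1x_2)^3\big((bx_1)^2-(bx_2)^2\big)&bb,\ aa&(ab)^{N+2}(x_1x_2)(bx_1)^2&4&N+9\\
\mathrm{III}&(bx_1)^2\otimes x_1&bb&(ab)^{N+2}\otimes x_1&1&N+5\\
\mathrm{IV}&(bx_1)^5\otimes b&bb&(ab)^{N+2}(bx_1)^3\otimes b&3&N+8
\end{array}
$$

\begin{lemma}\label{lem:coeff}
In each of the four cases, $\mu$ occurs in $\partial\phi$.
\end{lemma}

\begin{proof}
Up to a nonzero factor, $\partial\phi$ is a Taylor coefficient of $\phi$. Write $w=(ab)$, $y=(x_1x_2)$ and $p=(bx_1)$. After each substitution below, we set to zero all variables $(uv)$ which do not occur in $\mu$.

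In case I, substitute $x_1+t_1a$ for $x_1$ and $x_2+t_2a+ub$ for $x_2$. Then $\phi$ becomes $w^{N+2}t_1t_2(y+t_1uw)^2$. The coefficient of $t_1^2t_2u$ is $2w^{N+3}y$.

In case II, substitute $x_1+ta$ and $x_2+ub$. Then $\phi$ becomes
$$w^N\big(y-u(p-tw)\big)^3\big((p-tw)^2+u^2w^2\big).$$
The coefficient of $u^2$ is $w^N(3y(p-tw)^4+y^3w^2)$, so that of $t^2u^2$ is $18w^{N+2}yp^2$.

In cases III and IV, substitute $x_1+ta$. The coefficient of $t^2$ is $w^{N+2}\otimes x_1$ in case III and $10w^{N+2}p^3\otimes b$ in case IV.
\end{proof}

\begin{proposition}\label{prop:four}
In each of the four cases, and for every odd $N\geq1$, the function $\Phi$ on $A_{r,s}$ is nonzero.
\end{proposition}

\begin{proof}
Build a graph $G$ from $\mu$ and the given feet. By Proposition~\ref{prop:term}(3) and Lemma~\ref{lem:coeff}, the term with the pair $\{a,b\}$ and $X=\{x_1,\dots,x_n\}$ is nonzero. We must examine the other terms.

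\emph{Case I.} There are two branches of length $1$, and their tips are joined by the edge $y$ coming from the factor $(x_1x_2)$. The $a$-edge and the $b$-edge each carry $N+3\geq4$ ends coming from the factors $(ab)$. So we can make $G$ a test graph with $\ell=2$, and Corollary~\ref{cor:test} applies. If $y$ were in $X$, its chord would have two interior vertices, contrary to Proposition~\ref{prop:term}(2). Hence $X=\{x_1,x_2\}$.

\emph{Case II.} The chord $x_1$ has three interior vertices. Divide it into branches of lengths $2$ and $1$, and attach the edge $y$ at the vertex which is not a tip. The chord $x_2$ gives one branch of length $1$, and its other foot carries just a leg. Thus the $a$-edge has $N+3\geq 4$ interior vertices from which no branch leaves, and the $b$-edge has $N+4$. We can again make $G$ a test graph with $\ell=2$. Since there are three branches, one edge of $X$ has both ends at tips of branches, and only $x_1$ has this property. The other edge of $X$ is $x_2$ or $y$. It is not $y$, since $y$ has an end on a branch already used by $x_1$.

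\emph{Case III.} There is one branch, of length $1$, and we make $G$ a test graph with $\ell=1$. The legs at the tip of the branch are the hair and an end of $x_1$, so $X=\{x_1\}$.

\emph{Case IV.} Here we arrange $G$ differently. View it as the circle $b$ with two chords $a$ and $x_1$, and make the two feet of each chord adjacent on the circle. There are $N+2$ edges from the first chord to the circle and three from the second. Put the oriented edge of each chord between two of its interior vertices. Put the oriented edge $b$ between the base of the hair and the end of an edge whose other end is at a vertex with only one leg.

Exactly six vertices now carry two legs, and $a,b,x_1$ are the only oriented edges with both ends at such vertices. In an admissible partition, each of these six vertices carries an end of one of the three edges outside $Y$. These edges must therefore be $a,b,x_1$. The cycles $a$ and $x_1$ are disjoint, so the only other possible term has the pair $\{x_1,b\}$ and $X=\{a\}$.

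If $N>1$, this term vanishes by Proposition~\ref{prop:term}(1), since $N+2>D$. If $N=1$, make the two chords identical copies, one a translate of the other along the circle. Direct all six edges from the chords to the circle, and attach them on the same side of it. Exchanging the names of the chords then gives a graph which differs from $G$ only by sliding vertices along the $b$-edge. By Proposition~\ref{prop:term}(3) the two terms are equal, so their sum is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
Cases I and II give $A_{r,0}\neq0$ for all $r\geq9$. Cases III and IV give $A_{r,1}\ne0$ for $r=6$ and for all $r\geq8$. Now apply \eqref{eq:groups}.

The remaining cases are the computations of \cite{Ohashi,Bartholdi,BW,GVW}, collected in \cite[Table 1]{GVW}. The top cohomology of $\Out(F_r)$ vanishes for $r\le6$, and has dimensions $1$ and $3$ for $r=7$ and $r=8$. That of $\Aut(F_r)$ vanishes for $r\le5$, and has dimension $2$ for $r=7$.
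\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
A nonzero function $\Phi$ on $A_{r_0,s}$ is a multiple of $z_\phi^\sharp\circ\kappa^m$. It therefore factors through $A_{r,s+2(r_0-r)}$ for every $r$ with $n+2\le r\le r_0$. All of these spaces have the same degree, and they must all be nonzero.

Cases I and II thus cover every even $d\geq16$ with $4\le r\le d/2+1$. Cases III and IV cover every odd $d\geq15$ with $3\le r\le d/2+1$. Finally, for $r=3$ and $d$ even, \cite[Theorem 1.1]{Conant} shows that $m_\lambda(3)>0$ whenever $\lambda_1>\lambda_2>\lambda_3$ are all even. Take $\lambda=(d-6,2,0)$.
\end{proof}

\section{The growth of $H_{1,r}$}

In this section we fix $s$ and let $r$ be large. Choose $n\equiv s \pmod 2$ with $|n-r/\log r|\le1$.

\subsection{A family of multigraphs}

Let $P$ be the set of pairs $\{i,j\}\subset\{1,\dots,n\}$ with $|i-j|\geq3$, so that $|P|=\binom{n-2}{2}$. For each $S\subset P$ with $|S|=r-7n$, we define a multigraph $\gamma_S$ on the vertices $1,\dots,n$, with $s$ labeled hairs.

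Start with the edges in $S$, and attach hair $j$ at vertex $j$ for $1\le j\le s$. Possibly add the edge $\{1,3\}$, as explained below. Then, for $i=1,\dots,n-1$ in turn, join $i$ to $i+1$ by a multiple edge chosen to make the valence of $i$ odd, hairs included. Use multiplicity $4$ or $5$ for $i=1$, and multiplicity $2$ or $3$ for $i>1$. Since $n\equiv s\pmod 2$, the valence of the last vertex is odd as well.

Let $E$ be the total number of edges, not counting hairs. Adding the edge $\{1,3\}$ changes exactly two of the multiplicities, each by one, so it changes the parity of $E$. We include it or not so that
$$N=r-3n-2-E$$
is odd. We have $r-5n\le E\le r-4n$, so $N\geq n-2\geq1$.

The multiple edges of $\gamma_S$ form a path through all the vertices, with a distinguished end. Hence the only vertex map which can be an isomorphism between two of these multigraphs is the identity, even if hair labels are ignored. Since $E$ takes at most $n+1$ values, we can choose a family of
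\begin{equation}\label{eq:K}
K\geq\frac1{n+1}\binom{|P|}{r-7n}
\end{equation}
sets $S$ with the same $E$, and so with the same $N$. Let $\mathcal F$ be the collection of the $s!\,K$ multigraphs obtained from these by permuting the hair labels.

\subsection{Linear independence}

For $\gamma\in\mathcal F$, let $\mu_\gamma(x)$ be the monomial with a factor $(x_ix_j)$ for each edge $\{i,j\}$, $i<j$, and a tensor factor $x_i$ for each hair at $i$. Put
$$f_\gamma(b;x)=\prod_{i=1}^n(bx_i)^2\sum_{\pi\in\Sigma_n}\mu_\gamma(x_{\pi(1)},\dots,x_{\pi(n)}).$$
This is odd in each $x_i$ because all valences are odd. Lemma~\ref{lem:eis} gives a period element $\phi_\gamma$ with $D=2E+s$ and $m=N+2n+E$. As $n+2+m=r$, we obtain a linear function $\Phi_\gamma$ on $A_{r,s}$.

Build a graph $G_\gamma$ from the monomial $(ab)^{N+2n}\mu_\gamma$, with all feet on the $b$-edge. Divide each chord as evenly as possible into two branches. Valences in $\gamma$ are at most $n+6$, so every branch has length less than $n$. There are more than $2n$ factors $(ab)$, so we can make $G_\gamma$ a test graph with $\ell=n$.

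At the two tips of the chord $x_i$, for $i>1$, put ends of two of the edges joining $i$ to $i-1$. At the tips of $x_1$, put ends of two further edges joining $1$ to $2$. Then no edge of $\gamma$ has both ends at tips. We make these choices so that permuting the hair labels of $\gamma$ permutes those of $G_\gamma$.

\begin{proposition}\label{prop:diag}
For $\gamma,\gamma'\in\mathcal F$ we have $\Phi_\gamma(G_{\gamma'})\neq0$ if and only if $\gamma=\gamma'$. Hence $A_{r,s}$ contains a free $\Q[\Sigma_s]$-module of rank $K$.
\end{proposition}

\begin{proof}
The $2n$ branches of $G_{\gamma'}$ have total length $D$. By Corollary~\ref{cor:test}, a nonzero term has the pair $\{a,b\}$, and each edge of $X$ has both ends at tips of branches. So $X=\{x_1,\dots,x_n\}$. By Proposition~\ref{prop:term}(3), it remains to decide whether $(ab)^{N+2n}\mu_{\gamma'}$ occurs in $\partial\phi_\gamma$.

Substitute $x_i+t_ia$ for each $x_i$, and then set all $(ax_i)$ and $(bx_i)$ to zero. This kills $f_\gamma(a;x)$ and turns $\prod(bx_i)^2$ into $(ab)^{2n}\prod t_i^2$. The coefficient of $\prod t_i^2$ in $\phi_\gamma$ is therefore
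$$(ab)^{N+2n}\sum_{\pi\in\Sigma_n}\mu_\gamma(x_{\pi(1)},\dots,x_{\pi(n)}).$$
A summand is $\pm\mu_{\gamma'}$ only if $\pi$ is an isomorphism from $\gamma$ to $\gamma'$. This happens exactly when $\pi$ is the identity and $\gamma=\gamma'$.

It follows that the graphs $G_\gamma$ are linearly independent in $A_{r,s}$. They are permuted freely by $\Sigma_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Take $s=|\lambda|$. Proposition~\ref{prop:diag} gives $m_\lambda(r)\geq K$. For large $r$ we have $|P|/r\geq r/(3\log^2r)$. Using \eqref{eq:K} and $\binom uv\geq(u/v)^v$, we get
$$K\geq\frac1{n+1}\Big(\frac r{3\log^2r}\Big)^{r-7n}\geq\frac{r^{-7n}}{n+1}\Big(\frac r{3\log^2r}\Big)^{r}.$$
Since $r^{7n}\le e^{7r}r^7$, the lower bound holds with $c=1/(4e^7)$.

For the upper bound, (IHX) shows that $A_{r,s}$ is spanned by graphs whose spider is a single path with $2r+s$ legs in a row. Up to sign, such a graph is determined by the positions of the hairs and a pairing of the other legs. So
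$$m_\lambda(r)\le\dim A_{r,s}\le(2r+s)^s\,(2r-1)!!\,.$$
By Stirling's formula $(2r-1)!!\sim\sqrt2\,(2r/e)^r$, so this is less than $r^r$ for large $r$.
\end{proof}

\section{$\h_V^{\ab}$ in fixed genus and homology cobordisms}

Let $p_1,q_1,p_2,q_2$ be part of a symplectic basis of $V$. Let $\Phi$ be the function of case I, with $N\geq13$ odd, and put $\chi=\Phi\circ\Tr_0$. This is an $\SP(V)$-invariant function on the degree $2N+14$ part of $\h_V$, and it vanishes on brackets.

\begin{proposition}\label{prop:genus}
The function $\chi$ is nonzero.
\end{proposition}

\begin{proof}
Let $t$ be the spider of a graph built as in case I, with the following choices. The arm $A_2$ has length $2$, and $B_1$ and $B_2$ each have length at most $(N+7)/2$. Both branches lie on the $b$-edge, so the other foot of $x_1$ is a leg on the $b$-edge and the other foot of $x_2$ is a leg on the $a$-edge. The spider is $2$-long. All legs and branches along the $b$-edge are attached on the same side.

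Label the legs as follows. The ends of the $N+3$ edges coming from the factors $(ab)$ get $p_1$ on the $a$-edge and $q_1$ on the $b$-edge. Each of the edges $a$ and $b$ gets $p_2$ at one end and $q_2$ at the other. Each branch gets $p_2$ and $q_2$, in the same cyclic order. The two remaining legs, which are the feet just mentioned, get $p_2$ and $q_2$ respectively.

In $\Tr_0(t)$, direct every edge from a label $p_i$ to a label $q_i$, so that all coefficients are $1$. Consider a nonzero term of $\Phi$ on one of the resulting graphs. By Lemma~\ref{lem:long}, its theta graph is made of the middle edge and the four arms, joined in pairs at their tips. Since $(ab)^N$ divides $\partial\phi$, Proposition~\ref{prop:term}(3) shows that each of the two long edges of this theta graph has at least $N$ interior vertices. As $2+(N+7)/2<N$, the arm $A_2$ cannot be joined to $B_1$ or $B_2$. The labels at the tips then force the pair to be the original $\{a,b\}$.

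By Proposition~\ref{prop:term}(2), each edge of $X$ joins a branch to a leg on an arm. The labels force these legs to be the two feet. This can be done in two ways, and the two remaining legs of the branches must then be joined to each other. Finally, the labels $p_1$ and $q_1$ can be paired in $(N+3)!$ ways.

These $2(N+3)!$ graphs differ only by sliding vertices along the $b$-edge. By Proposition~\ref{prop:term}(3) their terms are all equal, and by Lemma~\ref{lem:coeff} they are nonzero. Hence $\chi(t)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
The numbers $2N+14$, for odd $N\geq13$, are the multiples of $4$ which are at least $40$. So Proposition~\ref{prop:genus} gives the first statement.

For the second we follow Massuyeau and Sakasai \cite{MS}, and take $V$ to be the first homology of the surface. A symplectic expansion of the fundamental group gives a homomorphism
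$$\rho\colon\mathcal C_g\to\exp(\widehat\h_V)\rtimes\SP(V),$$
where $\widehat\h_V$ is the degree completion. On the $d$-th term $\mathcal C_g[d]$ of the Johnson filtration, the $\SP(V)$ component of $\rho$ is trivial and $\log\rho$ begins in degree $d$. Its leading term is the $d$-th Johnson homomorphism, whose image spans the degree $d$ part of $\h_V$ \cite{GL}.

Let $\chi$ be one of our functions, of degree $d$. It is invariant and vanishes on brackets, so by the Baker--Campbell--Hausdorff formula $(\exp\xi,A)\mapsto\chi(\xi)$ is a homomorphism to $\Q$. Its composition with $\rho$ is nonzero on $\mathcal C_g[d]$ and zero on $\mathcal C_g[d+1]$. The homomorphisms $\mathcal C_g\to\Q$ obtained for different $d$ are therefore linearly independent.
\end{proof}

\end{document}
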